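\documentclass[11pt]{amsart}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{{\mathbb{A}}}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BG}{{\mathbb{G}}}
\newcommand{\BH}{{\mathbb{H}}}
\newcommand{\BP}{{\mathbb{P}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CM}{{\mathcal M}}
\newcommand{\CN}{{\mathcal N}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bE}{{\mathbf E}}
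\newcommand{\bF}{{\mathbf F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\MD}{\CM_{\mathrm{Dol}}}
\newcommand{\MB}{\CM_B}
\newcommand{\tH}{\widetilde H}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\wt}{wt}

\begin{document}
\title[Coniveau, motives, and P=W for $\SL_n$]{Coniveau, motives, and the P=W identity for $\SL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the perverse filtration of the $\SL_n$-Hitchin system is the coniveau filtration of the twisted $\SL_n$-character variety, in every rank. The same holds for generic character varieties of any connected reductive group. For $\SL_n$, we prove that the motive of the character variety is a direct sum of Tate motives whose multiplicities are the perverse numbers. We then compute these numbers by a closed formula on each isotypic component of the variant cohomology. In prime rank the formula reduces to a theorem of de Cataldo, Maulik, and Shen.
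\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Varieties are complex and cohomology has rational coefficients, unless we say otherwise.

Fix a nonsingular projective curve $C$ of genus $g\geq 2$ and coprime integers $n\geq 2$ and $d$. Non-abelian Hodge theory identifies the cohomology of the moduli space $\MD$ of $\SL_n$-Higgs bundles of degree $d$ with that of the twisted character variety $\MB$. De Cataldo, Hausel, and Migliorini \cite{dCHM} conjectured that the perverse and weight filtrations correspond:
\begin{equation}\label{PW}
P_kH^j(\MD)=W_{2k}H^j(\MB)=W_{2k+1}H^j(\MB).
\end{equation}
The group $\Gamma=\Pic^0(C)[n]$ acts on both sides. Its non-trivial characters $\kappa$ cut out the variant cohomology, which tautological classes do not reach. For $n$ prime, de Cataldo, Maulik, and Shen \cite[Theorem 1.5]{dCMS} computed both filtrations there: the variant part of $H^j$ has the single perversity $j-c_n$ and the single weight $2(j-c_n)$, where
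\[
c_n=n(n-1)(g-1).
\]

The identity (\ref{PW}) has since been proved for $\GL_n$ \cite{MS2,HMMS}. For $\SL_n$, Wen \cite{Wen} proved that $P$ is multiplicative. A recent preprint of Su \cite{Su2} proves (\ref{PW}) for generic character varieties of all reductive groups, and these include $\MB$ for every $n$.

The identity does not say which subvarieties of $\MB$ carry a class of given perversity. For composite $n$, it also does not compute the two filtrations. We address both points. Let $N^cH^j(\MB)$ be the space of classes that vanish outside some closed algebraic subset of codimension at least $c$.

\begin{thm}\label{thm0.1}
For every $n$ we have
\[
P_kH^j(\MD)=N^{j-k}H^j(\MB).
\]
Moreover, the perverse Leray spectral sequence of the Hitchin map and the coniveau spectral sequence of $\MB$ are isomorphic from $E_2$ on. The equality of filtrations holds also for every connected reductive group and every generic tuple of semisimple local monodromies.
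\end{thm}

By \cite{dCM}, this says that a class vanishes over a general affine $(c-1)$-plane in the Hitchin base if and only if it is supported in codimension $c$ on the character variety. For $\SL_n$ we lift (\ref{PW}) to motives.

\begin{thm}\label{thm0.2}
For every $n$, the motive of $\MB$ over $\overline{\BQ}$, with rational coefficients, is
\[
M(\MB)\simeq\bigoplus_{k,j}\BQ(k)[j]^{\oplus \dim\Gr^P_kH^j(\MD)}.
\]
In particular, all the cohomology of $\MB$, including the variant part, is spanned by classes of higher Chow cycles.
\end{thm}

Our third result determines the multiplicities, and so extends \cite[Theorem 1.5]{dCMS} to all ranks.

\begin{thm}\label{thm0.3}
Let $\kappa$ be a character of $\Gamma$ of order $m$. The dimensions of
\[
\Gr^P_kH^j(\MD,\BC)_\kappa=\Gr^W_{2k}H^j(\MB,\BC)_\kappa
\]
are given by the closed formula (\ref{formula}). These spaces vanish unless
\[
n(n-n/m)(g-1)\leq j-k\leq c_n,
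\]
and both bounds are attained.
\end{thm}

Thus the vanishing $P_{j-c_n-1}H^j=0$ holds in every rank, while $j-k$ is constant on the variant cohomology only when $n$ is prime. Precise statements are in Section \ref{Sec1.5}. We use Su's theorem to pass between $P$ and $W$. The equality of $W$ and $N$, and the formula for the perverse numbers, do not depend on it.

Section \ref{Sec2} proves Theorems \ref{thm0.1} and \ref{thm0.2}. The cell decomposition used there, and the idea of splitting weights by curious hard Lefschetz, come from Mellit \cite{Me1}; see \cite{Su2} for cells in other types. Su \cite{Su1} asked whether Mellit's degeneration to non-regular monodromy has a motivic version. We replace the degeneration by an Euler class argument. The weights of the tautological classes were found by Shende \cite{Sh}.

Sections \ref{Sec3}--\ref{Sec5} prove Theorem \ref{thm0.3}. The endoscopic decomposition of Maulik--Shen \cite{MS1} reduces it to the traces of deck transformations on the perverse graded cohomology of $\GL_r$-Hitchin systems, and we compute these traces. For the identity element, the answer is the expression conjectured by Hausel and Rodriguez-Villegas \cite{HRV}, whose pure part was established in \cite{SV}. The use of Higgs bundles with a section follows the proposal of \cite{CDP,CDDP}. The point counts build on \cite{HLRV,Sch,MoS,Me2}. In particular, finding local factors by comparison with $\BP^1$ is an idea of Mellit \cite{Me2}.

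\section{Moduli spaces and filtrations}\label{Sec1}

\subsection{Moduli spaces}
Fix $L\in\Pic^d(C)$. The variety $\MD$ parametrizes stable Higgs bundles $(E,\theta)$ of rank $n$ with $\det E\simeq L$ and $\Tr\theta=0$. Its Hitchin map $\pi:\MD\to\Lambda$ is proper, and
\[
\delta:=\dim\Lambda=\tfrac12\dim\MD=(n^2-1)(g-1).
\]
The variety $\MB$ is the quotient by conjugation of the set of $(a_i,b_i)\in\SL_n^{2g}$ with $\prod[a_i,b_i]=e^{2\pi\sqrt{-1}d/n}$. Both varieties are nonsingular, and the identification of their cohomology is $\Gamma$-equivariant \cite[Section 1.3]{dCMS}.

\subsection{Two spectral sequences}
By the decomposition theorem \cite{BBD}, $R\pi_*\BQ\simeq\bigoplus_k\CP^k[-k]$ with $\CP^k[\dim\Lambda]$ perverse. The perverse Leray spectral sequence degenerates at
\[
E_2^{c,k}=H^c(\Lambda,\CP^k)=\Gr^P_kH^{c+k}(\MD).
\]
We use the same normalization for other Hitchin maps and for compact supports.

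For a nonsingular variety $X$, let $\CH^k$ be the Zariski sheaf associated with $U\mapsto H^k(U)$. The Leray spectral sequence of $X^{\mathrm{an}}\to X_{\mathrm{Zar}}$ is
\begin{equation}\label{BO}
E_2^{c,k}=H^c(X,\CH^k)\Longrightarrow H^{c+k}(X).
\end{equation}
By Bloch--Ogus and Deligne \cite{BO}, it agrees with the coniveau spectral sequence from $E_2$ on, and it induces the filtration $N$.

\subsection{Reductive groups}
Let $G$ be a connected reductive group, and let $O_1,\dots,O_l$, $l\geq 1$, be the conjugacy classes of semisimple elements $s_1,\dots,s_l$. For any $g\geq 0$, put
\[
Y=\Big\{(a_i,b_i,x_j)\in G^{2g}\times\prod_jO_j:\ \prod_i[a_i,b_i]\prod_jx_j=1\Big\},\qquad \MB^G=Y/\!\!/G.
\]
We assume that $Y\neq\emptyset$ and that the classes are \emph{generic}: if $H$ is a Levi subgroup of a proper parabolic subgroup and $s_j'\in O_j\cap H$, then $\prod s'_j\notin[H,H]$. Then no point of $Y$ lies in a proper parabolic subgroup. So $Y$ is nonsingular, $G_{\mathrm{ad}}$ acts properly on it, and $\MB^G$ is equidimensional with finite quotient singularities. Let $\MD^G$ be the moduli space of parabolic $G$-Higgs bundles that corresponds to $\MB^G$ under tame non-abelian Hodge theory. Taking $G=\SL_n$, $l=1$, and $s_1=e^{-2\pi\sqrt{-1}d/n}$ gives back $\MB$ and $\MD$.

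\begin{thm}[Su {\cite[Section 1.3]{Su2}}]\label{thmSu}
The identity (\ref{PW}) holds for $\MD^G$ and $\MB^G$.
\end{thm}

\subsection{Hook series}
For a box $s$ of a partition $\lambda$, let $a$, $l$, and $h=a+l+1$ be its arm, leg, and hook lengths. Let $\mathbf u=(u_i)$ be the eigenvalues of a symplectic matrix. Define rational functions $\BH_r(z,w;\mathbf u)$ by
\begin{multline}\label{hook}
\sum_\lambda T^{|\lambda|}\prod_{s\in\lambda}\frac{\prod_i(z^{2a+1}-u_iw^{2l+1})}{(z^{2a+2}-w^{2l})(z^{2a}-w^{2l+2})}\\
=\exp\Big(\sum_{r,j\geq1}\frac{\BH_r(z^j,w^j;\mathbf u^j)\,T^{rj}}{j\,(z^{2j}-1)(1-w^{2j})}\Big),
\end{multline}
where $\mathbf u^j=(u_i^j)$. When all $u_i$ equal $1$, this is the series of \cite{HRV}. For $e\mid m$, let $\mathbf u_{m,e}$ be the list of roots of $(x-1)^2(x^e-1)^{(2g-2)m/e}$.

\subsection{Main results}\label{Sec1.5}
We call a motive \emph{mixed Tate} if it lies in the thick subcategory generated by the objects $\BQ(k)$ in Voevodsky's category with rational coefficients \cite{MVW}.

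\begin{thm}\label{thmA}
The motive of $\MB^G$ is mixed Tate, and
\[
W_{2k}H^j(\MB^G)=N^{j-k}H^j(\MB^G).
\]
If $\MB^G$ is nonsingular, then (\ref{BO}) degenerates at $E_2^{c,k}=\Gr^W_{2k}H^{c+k}(\MB^G)$.
\end{thm}

Theorems \ref{thmSu} and \ref{thmA} imply Theorem \ref{thm0.1}. Next, let $I^{k,j}\subset H^j(\MB)$ be the image of the higher Chow group $\mathrm{CH}^k(\MB,2k-j)_\BQ$ under the cycle map.

\begin{thm}\label{thmB}
The isomorphism of Theorem \ref{thm0.2} holds. Furthermore,
\[
P_kH^j(\MD)=\bigoplus_{i\leq k}I^{i,j},\qquad \mathrm{CH}^k(\MB)_\BQ\xrightarrow{\ \simeq\ }P_kH^{2k}(\MD).
\]
\end{thm}

\begin{thm}\label{thmC}
If $\kappa$ has order $m$, and $\mu$ is the M\"obius function, then
\begin{multline}\label{formula}
\sum_{k,j}(-1)^j\dim\Gr^P_kH^j(\MD,\BC)_\kappa\cdot z^{2\delta-j}w^{2k-j}\\
=\frac{1}{m\,(z-w)^{2g}}\sum_{e\mid m}\mu(e)\,\BH_{n/m}(z,w;\mathbf u_{m,e}).
\end{multline}
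\end{thm}

For each $m\mid n$ there are $m^{2g}\prod_{p\mid m}(1-p^{-2g})$ characters of order $m$. So (\ref{formula}) determines the mixed Hodge polynomial and the motive of $\MB$.

\begin{rmk}
We have $\BH_1=\prod_i(z-u_iw)$. For $m=n$ prime, the right side of (\ref{formula}) is therefore
\[
\tfrac1n\big((z-w)^{(n-1)(2g-2)}-(z^{n-1}+z^{n-2}w+\dots+w^{n-1})^{2g-2}\big).
\]
It is homogeneous of degree $2\delta-2c_n$, which recovers \cite[Theorem 1.5]{dCMS}. For $n=g=2$ it equals $-2zw$, and the $15$ non-trivial characters give the $30$ variant classes of degree $5$.
\end{rmk}

\section{Motives of character varieties}\label{Sec2}

\subsection{Weights and coniveau}

\begin{prop}\label{prop2.1}
Let $X$ be an equidimensional variety which is a rational homology manifold, and assume that $M(X)$ is mixed Tate. Then $W_{2k}H^j(X)=N^{j-k}H^j(X)$. If $X$ is nonsingular, then (\ref{BO}) degenerates at $E_2^{c,k}=\Gr^W_{2k}H^{c+k}(X)$.
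\end{prop}

\begin{proof}
Let $\bB$ be the effective motivic complex representing singular cohomology. Its cohomology sheaves are the $\CH^k$. The K\"unneth formula for $U\times\BG_m$ shows that the contraction $(\CH^k)_{-1}$ is $\CH^{k-1}$; see \cite[Lectures 23, 24]{MVW}. Hence
\[
\Hom(\BQ(i)[i],\CH^k[c])=H^c(\mathrm{Spec}\,\BC,\CH^{k-i}),
\]
and this vanishes unless $k=i$. It follows that
\begin{equation}\label{orth}
\begin{aligned}
\Hom(\BQ(i),(\tau_{\leq k}\bB)[*])&=0\quad\text{for } i>k,\\
\Hom(\BQ(i),(\tau_{>k}\bB)[*])&=0\quad\text{for } 0\leq i\leq k.
\end{aligned}
\end{equation}

The effective mixed Tate motive $M=M(X)$ has a weight triangle $M_{>k}\to M\to M_{\leq k}$ \cite{Lev}. Here $M_{>k}$ is an iterated extension of shifts of $\BQ(i)$ with $i>k$, and $M_{\leq k}$ of shifts of $\BQ(i)$ with $0\leq i\leq k$. By (\ref{orth}),
\[
\Hom(M,(\tau_{\leq k}\bB)[j])=\Hom(M_{\leq k},(\tau_{\leq k}\bB)[j])=H^j(M_{\leq k}).
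\]
The cohomology sequence of the triangle consists of morphisms of mixed Hodge structures \cite{Hu}. The weights of $H^*(M_{\leq k})$ are at most $2k$, and those of $H^*(M_{>k})$ exceed $2k$. So the connecting maps vanish, and
\begin{equation}\label{trunc}
\Hom(M,(\tau_{\leq k}\bB)[j])\xrightarrow{\ \simeq\ }W_{2k}H^j(X).
\end{equation}
For $X$ nonsingular, (\ref{BO}) is the spectral sequence of the filtration $\tau_{\leq k}\bB$. Thus (\ref{trunc}) proves the proposition in this case.

In general, take a resolution $f:X'\to X$ and $\alpha\in W_{2k}H^j(X)$. By (\ref{trunc}), $f^*\alpha$ lifts to $\tau_{\leq k}\bB$, so it vanishes outside a closed subset $Z'$ of codimension at least $j-k$. The open set $U=X\smallsetminus f(Z')$ is a rational homology manifold, so $H^*(U)\to H^*(f^{-1}U)$ is injective. Hence $\alpha\in N^{j-k}H^j(X)$.

Conversely, let $Z\subset X$ be closed of codimension at least $j-k$, and put $e=\dim X$. We have $H^j_Z(X)=H_c^{2e-j}(Z)^\vee(-e)$. The weights of $H^i_c(Z)$ are at least $2(i-\dim Z)$. Therefore the weights of $H^j_Z(X)$ are at most $2k$.
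\end{proof}

\subsection{Cells}
In this subsection and the next, the constructions can be made over any algebraically closed subfield of $\BC$ over which the data are defined. Choose a Borel subgroup $B=TU$ with $s_j\in T$. Put $\widetilde O_j=G\times_Bs_jU$, with its natural map $\tilde x_j\mapsto x_j$ to $G$, and
\[
X=\Big\{(a_i,b_i,\tilde x_j)\in G^{2g}\times\prod_{j=1}^l\widetilde O_j:\ \prod_i[a_i,b_i]\prod_jx_j\in U\Big\}.
\]

\begin{lem}\label{lem2.2}
The motive with compact supports $M^c(X)$ is mixed Tate.
\end{lem}

\begin{proof}
We follow the method of \cite{Me1}. By localization and homotopy invariance, we may pass to strata and multiply by affine spaces. Call a map from a torus to $N_G(T)$ \emph{monomial} if it is a translate of a homomorphism to $T$.

Stratify $X$ by the Bruhat cells of the $a_i,b_i$ and the Schubert cells below the $\tilde x_j$. After multiplying a stratum by an affine space, we can write
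\[
a_i=u_1\nu u_2,\qquad b_i=u_3\nu'u_4,\qquad x_j=u\,\dot ws_j\,v\,\dot w^{-1}u^{-1}.
\]
Here $u_1,\dots,u_4,u,v$ range freely over $U$, and $\nu,\nu'$ range over fixed cosets of $T$ in $N_G(T)$. We have
\[
[a_i,b_i]=u_1\,\nu\,(u_2u_3)\,\nu'\,(u_4u_2^{-1})\,\nu^{-1}\,(u_1^{-1}u_4^{-1})\,\nu'^{-1}\,u_3^{-1}.
\]
The first four unipotent factors are coordinates on $U^4$. Absorb the last unipotent factor of each $[a_i,b_i]$ or $x_j$ into the first factor of the next one; this is a triangular change of coordinates. The equation of the stratum becomes
\[
v_1\nu_1v_2\nu_2\cdots v_p\nu_p\in U,
\]
with $v_i\in U$ free and $\nu_i:T^{2g}\to N_G(T)$ monomial.

For a simple root $\alpha$, let $x_{\pm\alpha}$ be the root subgroups, and let $n_\alpha$ be the image of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Using a reduced word, write $v_i\nu_i$ as a product of factors $x_\alpha(y)n_\alpha$, followed by a monomial map to $T$ and by an element of $U$. Absorb that element into $v_{i+1}$, working from left to right. Up to affine factors, the equation now says that a product of monomial maps to $T$ and of factors $x_\alpha(y)n_\alpha$, with independent $y\in\BA^1$, lies in $U$.

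We claim that the parameter space of each partial product has a stratification by products $S\times\BA^e$, with $S$ a torus over $T^{2g}$, on which the product has the form $u\nu u'$. Here $u,u'$ are morphisms to $U$, and $\nu:S\to N_G(T)$ is monomial. Multiplication by a monomial map to $T$ preserves this form. For a factor $x_\alpha(y)n_\alpha$, we have $u'x_\alpha(y)n_\alpha\in x_\alpha(y+c)n_\alpha U$ with $c$ a regular function on the stratum. Replace $y$ by $y+c$, and let $w$ be the class of $\nu$ in the Weyl group.

If $w\alpha>0$, then $\nu x_\alpha(y)n_\alpha\in U\nu n_\alpha$, and $y$ is a new affine coordinate. If $w\alpha<0$, we separate two strata. On $y=0$ the new monomial map is $\nu n_\alpha$. On $y\neq0$, the identity
\[
x_\alpha(y)n_\alpha=x_{-\alpha}(y^{-1})\,\alpha^\vee(y)\,x_\alpha(-y^{-1})
\]
gives the monomial map $\nu\alpha^\vee(y)$ on $S\times\BG_m$. This proves the claim.

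Finally, $u\nu u'\in U$ means $\nu=1$. This equation defines a finite, possibly empty, disjoint union of tori in $S$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
Add one more puncture, with $s_{l+1}=1$. Let $O'_j\subset\widetilde O_j$ be the locus where $x_j$ is semisimple. The semisimple elements of $s_jU$ form one closed $U$-conjugacy class. So $O'_j=G/Z_B(s_j)$ is closed and nonsingular, and $O'_j\to O_j$ is smooth and projective. Its fiber $Z_G(s_j)/Z_B(s_j)$ is a disjoint union of flag varieties of $Z_G(s_j)^0$. The normal bundle of $O'_j$ is associated with $\mathrm{Lie}\,Z_U(s_j)$, so it is the relative cotangent bundle of $O'_j\to O_j$.

Let $Y'\subset\widetilde Y$ be defined by the equation $\prod[a_i,b_i]\prod_{j\leq l+1}x_j=1$ in
\[
G^{2g}\times\prod_{j\leq l+1}O'_j\ \subset\ G^{2g}\times\prod_{j\leq l+1}\widetilde O_j.
\]
By genericity, no solution lies in a proper parabolic subgroup. Its centralizer is therefore finite modulo the center. Hence the product map to $[G,G]$ is submersive at each solution, even if the $\tilde x_j$ move only in their $G$-orbits. Thus $Y'$ and $\widetilde Y$ are cut out transversally. The projection $f:Y'\to Y$ is smooth and projective, say of relative dimension $e$, and the normal bundle of $\iota:Y'\hookrightarrow\widetilde Y$ is $\Omega_{Y'/Y}$.

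The maps induced by $f$ and $\iota$, together with their Gysin maps, give
\[
M(Y)(e)[2e]\to M(Y')\to M(\widetilde Y)\to M(Y')(e)[2e]\to M(Y)(e)[2e].
\]
By the self-intersection formula, the composition is multiplication by $f_*c_e(\Omega_{Y'/Y})$. Up to sign this is the Euler characteristic of a fiber, which is non-zero. So a twist of $M(Y)$ is a summand of $M(\widetilde Y)$.

Now $\widetilde Y=G\times_BX$ is stratified by products of $X$ with Schubert cells. By Lemma \ref{lem2.2} and duality, $M(\widetilde Y)$ is mixed Tate. Hence so is $M(Y)$.

We pass to the quotient as in \cite{To}. With rational coefficients, a separated Deligne--Mumford stack and its coarse space have the same motive \cite{Ch}. Therefore $M(\MB^G)$ is the homotopy colimit of the simplicial motive $M(Y\times G_{\mathrm{ad}}^{\bullet})$. The motive $M(G_{\mathrm{ad}})$ is mixed Tate by the Bruhat decomposition. So $M(\MB^G)$ lies in the localizing subcategory generated by the $\BQ(k)$. Being compact, it lies in the thick subcategory they generate. Proposition \ref{prop2.1} gives the remaining assertions. \qed

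\subsection{Proof of Theorem \ref{thmB}}
We work over $\overline\BQ$. By Borel's computation of $K$-groups, mixed Tate motives over $\overline\BQ$ carry a $t$-structure whose heart is Tannakian. In the heart, $\Gr^W$ is exact, pure objects are sums of Tate objects, and $\Hom(M,M'[i])=0$ for $i\geq2$. The Betti realization is exact, faithful, and compatible with weights. See \cite{Lev} and \cite[Sections 1, 2]{DG}. It follows that
\[
M(\MB)^\vee\simeq\bigoplus_j\mathsf h^j[-j],
\]
where $\mathsf h^j$ lies in the heart and realizes to $H^j(\MB)$.

The group $H^2$ has no variant part, by (\ref{endo}) below. It is therefore spanned by the tautological class $\eta$, which is relatively ample for $\pi$ and has weight $4$; see \cite[Section 3.3]{dCMS} and \cite{Sh}. Thus $\mathsf h^2\simeq\BQ(-2)$, and cup product with $\eta$ is a morphism $\mathsf h^j(-2)\to\mathsf h^{j+2}$. By relative hard Lefschetz and Theorem \ref{thmSu}, $\Gr^WH^*(\MB)$ has a basis made of strings
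\[
v_0,\ v_1=\eta v_0,\ \dots,\ v_p=\eta^pv_0,\qquad \eta v_p=0,
\]
where $v_i$ has weight $2(\delta-p+2i)$.

Omitting Tate twists, consider the subobject
\[
F^k=\sum_{a,b\geq0,\ a-b=k-\delta}\eta^a\big(\ker\eta^{a+b+1}\big)\ \subset\ \bigoplus_j\mathsf h^j.
\]
Since $\Gr^W$ is exact, the associated graded of the term $(a,b)$ is spanned by the $v_i$ with $i\geq a$ and $p-i\leq b$. These have weight at least $2k$. Conversely, each $v_i$ of weight at least $2k$ occurs in the term with $a=i$. So $F^k$ is a complement to $W_{2k-2}$. Each $\mathsf h^j$ is therefore the sum of its weight graded pieces, and (\ref{PW}) gives the isomorphism of Theorem \ref{thm0.2}.

We have $\mathrm{CH}^k(\MB,2k-j)_\BQ=\Hom(M(\MB),\BQ(k)[j])$, over $\overline\BQ$ or $\BC$. A morphism $\BQ(i)[j']\to\BQ(k)[j]$ is zero on cohomology unless $(i,j')=(k,j)$. Hence $I^{k,j}$ is the cohomology of the summands $\BQ(k)[j]$, which gives the formula for $P_k$.

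Finally, $\Hom(\BQ(i)[j],\BQ(k)[2k])$ vanishes unless $i\leq k$ and $2k-j\leq k-i$. The summands that occur satisfy $j\leq 2i$, because $\MB$ is nonsingular. These inequalities force $(i,j)=(k,2k)$. So $\mathrm{CH}^k(\MB)_\BQ$ maps isomorphically to $I^{k,2k}=P_kH^{2k}$. \qed

\section{Counting bundles with a section}\label{Sec3}

In this section, $C$ is a nonsingular, projective, geometrically connected curve of any genus $g$ over $\BF_q$, with $q$ odd. Its zeta function is
\[
\zeta_C(t)=\frac{\prod_{i=1}^{2g}(1-\alpha_it)}{(1-t)(1-qt)}.
\]

\subsection{The generating series}
Fix a non-empty finite set $D\subset C(\BF_q)$, and integers $R_p\geq1$ prime to $q$ for $p\in D$. A parabolic bundle $\CE$ is a vector bundle $E$ with flags $E_p=V_p^0\supset\dots\supset V_p^{R_p}=0$. Using variables $X_p=(x_{p,1},\dots,x_{p,R_p})$, put
\[
\wt(\CE)=t^{\chi(E)}\prod_{p,i}x_{p,i}^{\dim V_p^{i-1}/V_p^i},\qquad
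A=\sum_{\CE}\frac{q^{h^0(E)}-1}{q-1}\wt(\CE).
\]
The sum is over isomorphism classes of absolutely indecomposable parabolic bundles. A superscript $(m)$ denotes the same series for $C\otimes\BF_{q^m}$. The operator $\psi_m$ raises $t$ and all $x_{p,i}$ to the $m$-th power. We write $\tH_\lambda[X]$ for the modified Macdonald polynomial with parameters $(qt,t^{-1})$.

\begin{thm}\label{thm3.1}
We have
\[
\exp\Big(\sum_{m\geq1}\frac{\psi_mA^{(m)}}{m}\Big)=\sum_\lambda\ \prod_{s\in\lambda}t^{(1-g)(2l+1)}\zeta_C(q^at^h)\prod_{p\in D}\tH_\lambda[X_p].
\]
\end{thm}

Let $D$ be one point. Letting $R_p$ grow, we regard $A$ as a symmetric function. Its Hall pairing with the complete symmetric function $h_n$ is the coefficient of $x_1^n$, and $\tH_\lambda[x_1]=x_1^{|\lambda|}$. Under the substitution
\begin{equation}\label{subst}
z^2=qt,\qquad w^2=t^{-1},\qquad zw=\sqrt q,\qquad u_i=\alpha_i/\sqrt q,
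\end{equation}
the factor of a box in Theorem \ref{thm3.1} becomes its factor in (\ref{hook}). Applying the theorem over all extensions of $\BF_q$, we obtain
\begin{equation}\label{Ah}
t^{-1}(1-t)(1-qt)\,\langle A,h_n\rangle=\BH_n(z,w;\mathbf u).
\end{equation}

\subsection{Nilpotent endomorphisms}
Let $\CT_b$ be the class of parabolic bundles such that every non-zero quotient bundle of $E$ has slope at least $-b$. It is closed under extensions and quotient bundles. In a given rank, $\chi$ is bounded below on $\CT_b$ and takes each value finitely often. For $\epsilon=0,1$, put
\[
\Phi_\epsilon=\sum_{\bE}\frac{q^{\epsilon h^0(E)}\wt(\CE)}{|\Aut\bE|},
\]
where $\bE=(\CE,\varphi)$ runs over the pairs with $\CE\in\CT_b$ and $\varphi$ a nilpotent endomorphism of $\CE$.

We apply the Krull--Schmidt argument of \cite{Sch}. An endomorphism is nilpotent, or invertible, exactly when it is so modulo the radical of $\End\CE$. There are $Q^{i^2-i}$ nilpotent matrices of size $i$ over $\BF_Q$, and
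\[
\sum_{i\geq0}\frac{Q^{i^2-i}y^i}{|\GL_i(\BF_Q)|}=\exp\Big(\sum_{j\geq1}\frac{y^j}{j(Q^j-1)}\Big).
\]
An indecomposable whose endomorphism ring has residue field $\BF_{q^e}$ is a Galois orbit of $e$ absolutely indecomposables. Since $q^{h^0}$ and $\wt$ are multiplicative on direct sums, we get
\begin{equation}\label{KS}
\log\Phi_\epsilon=\sum_{m\geq1}\frac{\psi_ma_\epsilon^{(m)}}{m},\qquad a_\epsilon=\sum_{\CE}\frac{q^{\epsilon h^0(E)}}{q-1}\wt(\CE).
\end{equation}
The last sum is over the absolutely indecomposable $\CE\in\CT_b$.

\subsection{Chains}
We identify parabolic bundles with vector bundles on the root stack of $C$ of order $R_p$ at each $p\in D$. If $\tilde p$ is the reduced point above $p$, its canonical bundle is $\omega=\Omega_C(\sum(R_p-1)\tilde p)$. We view $\bE$ as an $\CO[y]$-module, with $y$ acting by $\varphi$.

A \emph{chain} is a finite, possibly empty, sequence of non-zero pairs $\bF_1,\bF_2,\dots$, each a parabolic bundle with a nilpotent endomorphism, together with generically surjective $\CO[y]$-linear maps
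\[
\CO[y]\to\bF_1,\qquad \bF_i\otimes\omega^{-1}\to\bF_{i+1}.
\]
A chain has no non-trivial automorphism. Let $Z$ be the sum of $\prod_i\wt(\bF_i)$ over the isomorphism classes of chains.

\begin{prop}\label{prop3.2}
We have $Z=\exp\big(\sum_m\psi_mA^{(m)}/m\big)$.
\end{prop}

\begin{proof}
For two pairs $\bE=(\CE,\varphi)$ and $\bF=(\CF,\varphi')$ there is an exact sequence
\begin{multline*}
0\to\Hom(\bE,\bF)\to\Hom(\CE,\CF)\to\Hom(\CE,\CF)\to\Ext^1(\bE,\bF)\\
\to\Ext^1(\CE,\CF)\to\Ext^1(\CE,\CF)\to\Hom(\bF\otimes\omega^{-1},\bE)^\vee\to0.
\end{multline*}
The two self-maps are $f\mapsto\varphi'f-f\varphi$, and the last term comes from Serre duality. Hence
\begin{equation}\label{euler}
\frac{|\Ext^1(\bE,\bF)|}{|\Hom(\bE,\bF)|}=|\Hom(\bF\otimes\omega^{-1},\bE)|.
\end{equation}

For $\bG$ equal to $\CO[y]$ or to a pair, put
\[
\Phi(\bG)=\sum_{\bE:\ \CE\in\CT_b}\frac{|\Hom(\bG,\bE)|}{|\Aut\bE|}\wt(\CE).
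\]
Then $\Phi(\CO[y])=\Phi_1$. Sort the non-zero maps $\bG\to\bE$ by the saturation $\bF$ of the image and by the quotient $\bE'=\bE/\bF$. For fixed $\bG\to\bF$ and $\bE'$, the weighted number of extensions is
\[
\frac{|\Ext^1(\bE',\bF)|}{|\Hom(\bE',\bF)|\,|\Aut\bE'|}.
\]
If $\bF$ lies in $\CT_b$, then $\bE$ lies in $\CT_b$ exactly when $\bE'$ does. Provided all the $\bF$ lie in $\CT_b$, (\ref{euler}) gives
\[
\Phi(\bG)=\Phi_0+\sum_{\bG\to\bF}\wt(\bF)\,\Phi(\bF\otimes\omega^{-1}),
\]
summed over generically surjective maps with $\bF\neq0$.

Fix $n$, discard the terms of rank greater than $n$, and iterate from $\bG=\CO[y]$. Each $\bF_i$ is generically generated by copies of $\omega^{1-i}$, with $i\leq n$. So it lies in $\CT_b$ once $b$ is large, uniformly under extension of the ground field. We obtain $\Phi_1=Z\Phi_0$ up to rank $n$. By (\ref{KS}), $a_1-a_0$ is then independent of large $b$ up to rank $n$. Its terms are non-negative and every bundle lies in some $\CT_b$, so it equals $A$ up to rank $n$.
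\end{proof}

\subsection{An Euler product}
Let $K$ be the function field of $C$. The generic fiber of $\bF_i\otimes\omega^{i-1}$ is canonically $K[y]/y^{\lambda_i}$, for a partition $\lambda$. A chain of type $\lambda$ is thus a sequence of $y$-stable lattices in the spaces $K[y]/y^{\lambda_i}$ which contain $1$ and map into each other under the projections. It differs from the minimal chain $(\CO[y]/y^{\lambda_i})_i$ at finitely many points. The choices at these points are independent, and they depend only on the completed local rings.

Put $\|\lambda\|=\sum(i-1)\lambda_i=\sum_{s\in\lambda}l$. The weight is multiplicative in exact sequences, and $\chi(\Omega_C^{1-i})=(1-g)(2i-1)$. Therefore
\begin{equation}\label{prod}
Z=\sum_\lambda t^{(1-g)(2\|\lambda\|+|\lambda|)}\prod_{x\notin D}L_\lambda(q^{\deg x};t^{\deg x})\prod_{p\in D}L_\lambda^{R_p}[X_p].
\end{equation}
The local factors do not depend on $C$. We have $L_\lambda(q;t)\in1+t\BZ[[t]]$, and $L^R_\lambda[X]$ is a homogeneous polynomial of degree $|\lambda|$ over $\BZ((t))$.

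We need the leading term of $L^R_\lambda$. Set $x_{i+R}=tx_i$. The local weight of $\CO(i\tilde p)$ is $x_{i+1}$, so that of $\omega^{1-i}$ is $t^{1-i}x_i$. The simple sheaves at $\tilde p$ have weights $x_{i+1}/x_i$ for $1\leq i\leq R$. Hence, for $R\geq|\lambda|$,
\begin{equation}\label{lead}
L^R_\lambda[X]=t^{-\|\lambda\|}x^\lambda\cdot f\Big(\frac{x_2}{x_1},\dots,\frac{x_R}{x_{R-1}},\frac{tx_1}{x_R}\Big),
\end{equation}
where $f$ is a power series with constant term $1$.

\subsection{The projective line}
Put
\[
\beta=\sum_{i\geq1}\frac{q^i-1}{q-1}\,t^i=\frac{t}{(1-t)(1-qt)}.
\]

\begin{lem}\label{lem3.3}
Let $C=\BP^1$, with flags of length $R$ at $0$ and $\infty$ and of length $2$ at $1$. Use the variables $X$, $Y$, and $(1,\varepsilon)$ respectively. Then
\[
A=\beta\,e_1[X]e_1[Y]+\varepsilon\,\beta\sum_{n\geq1}e_n[X]e_n[Y]\pmod{\varepsilon^2}.
\]
\end{lem}

\begin{proof}
A parabolic bundle on $(\BP^1;0,\infty)$ is a sum of line bundles $\CO(a\tilde0+b\tilde\infty)$, with $(a,b)\in\BZ^2/\BZ(R,-R)$ \cite{GL}. This gives the constant term. Order these classes by the image of the product order on $\BZ^2$. A non-zero map from one line bundle to another exists exactly when the first class is at most the second. Such a map can be chosen non-zero at $1$.

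The coefficient of $\varepsilon$ counts such sums together with a line in the fiber at $1$. Suppose the result is indecomposable. Then the line projects non-trivially to every summand. Also the summands are pairwise incomparable, since a map between two of them could be used to cancel one of these projections. Conversely, for pairwise incomparable summands, all such lines are equivalent, and the resulting object has only scalar endomorphisms.

A set of $n$ pairwise incomparable classes lifts to a sequence $(a_i,b_i)_{i\in\BZ}$, with $a_i$ strictly increasing, $b_i$ strictly decreasing, and $(a_{i+n},b_{i+n})=(a_i+R,b_i-R)$. It is given by two $n$-element subsets of $\BZ/R$ and an order reversing bijection between their preimages in $\BZ$. Shifting the bijection by one step changes $\chi$ by one. So there is exactly one object for each monomial of $e_n[X]e_n[Y]$ and each value of $\chi$.

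The underlying line bundles on $\BP^1$ of two incomparable classes have degrees differing by at most one. Hence $h^0=\max(\chi,0)$, and summing over $\chi$ gives $\beta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3.1}}
Put $\Omega_\lambda=\prod_{s\in\lambda}t^{2l+1}\zeta_{\BP^1}(q^at^h)$ and $B_\lambda=\sum_{(i,j)\in\lambda}q^{j-1}t^{j-i}$. The $B_\lambda\in\BQ((t))$ are distinct, because the coefficient of $t^c$ determines the length of the $c$-th diagonal of $\lambda$.

We use two standard facts from \cite{GHT}, in plethystic notation. The first is the Cauchy identity
\begin{equation}\label{cauchy}
\Exp(\beta XY)=\sum_\lambda\Omega_\lambda\tH_\lambda[X]\tH_\lambda[Y].
\end{equation}
For the second, put $\mathsf M=(1-qt)(1-t^{-1})=-1/\beta$. The operator sending $F$ to the $v$-constant term of $F[X+\mathsf M/v]\Exp(-vX)$ has eigenvalue $1-\mathsf MB_\lambda$ on $\tH_\lambda$. Applying it to (\ref{cauchy}) gives
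\begin{equation}\label{cauchy2}
\Exp(\beta XY)\cdot\beta\sum_{n\geq1}e_n[X]e_n[Y]=\sum_\lambda B_\lambda\Omega_\lambda\tH_\lambda[X]\tH_\lambda[Y].
\end{equation}

By Proposition \ref{prop3.2} and Lemma \ref{lem3.3}, the left sides of (\ref{cauchy}) and (\ref{cauchy2}) are the coefficients of $1$ and $\varepsilon$ in $Z$. By (\ref{prod}), each is a linear combination of the products $L^R_\lambda[X]L^R_\lambda[Y]$.

Fix a degree $n\leq R$, and regard the two expressions as tensors $\mathsf K$ and $\mathsf K'$ over $\BQ((t))$. The tensor $\mathsf K$ is non-degenerate on symmetric polynomials of degree $n$, so its rank is the number of partitions of $n$. Hence the $L^R_\lambda$ form a basis of that space, and so do the $\tH_\lambda$. Both bases diagonalize $\mathsf K'\mathsf K^{-1}$, whose eigenvalues $B_\lambda$ are distinct. Thus each $L^R_\lambda$ is proportional to some $\tH_\mu$.

Now $\tH_\mu$ is proportional to Macdonald's $P_\mu[X/(1-t);qt,t]$, which is regular at $t=0$ and equals the Schur function $s_\mu$ there \cite[Chapter VI]{Mac}. Compare the lexicographically largest monomials in the lowest order in $t$. By (\ref{lead}), we get $\mu=\lambda$. Write $L^R_\lambda=\ell_\lambda\tH_\lambda$.

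Apply (\ref{prod}) to $\BP^1$ with $D=\{0\}$ and with $D=\{0,\infty\}$. Comparison with (\ref{cauchy}), with $Y=1$ in the first case, gives
\[
\ell_\lambda\prod_{x\neq0}L_\lambda(q^{\deg x};t^{\deg x})=\prod_{s\in\lambda}\zeta_{\BP^1}(q^at^h)=\ell_\lambda^2\prod_{x\neq0,\infty}L_\lambda(q^{\deg x};t^{\deg x}).
\]
So $\ell_\lambda=L_\lambda(q;t)$. Moreover, $\Theta(q;t)=L_\lambda(q;t)\prod_s(1-q^at^h)$ satisfies
\[
\prod_{x\in\BP^1}\Theta(q^{\deg x};t^{\deg x})=1
\]
for every odd $q$. Suppose some $\Theta(q;t)-1$ is non-zero, and choose $q$ so that its order in $t$ is minimal. Its leading coefficient appears in the product multiplied by $q+1$, a contradiction. Hence
\[
L_\lambda(q;t)=\prod_{s\in\lambda}(1-q^at^h)^{-1}.
\]
Substituting in (\ref{prod}) proves the theorem in ranks $n\leq\min R_p$. The general case follows by increasing the $R_p$ and setting the new variables to zero. \qed

\section{Automorphisms and perverse filtrations}\label{Sec4}

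Let $C$ again be a complex curve of genus $g\geq2$. Let $\CM_n(C)$ be the moduli space of stable $\GL_n$-Higgs bundles of degree $d$ prime to $n$. Its dimension is $2\delta'$, where $\delta'=n^2(g-1)+1$.

\begin{thm}\label{thm4.1}
Let $\sigma$ be an automorphism of $C$, with eigenvalues $\mathbf u$ on $H^1(C)$. Then
\[
\sum_{k,j}(-1)^j\Tr\big(\sigma\mid\Gr^P_kH^j(\CM_n(C))\big)\,z^{2\delta'-j}w^{2k-j}=\BH_n(z,w;\mathbf u).
\]
\end{thm}

The case $n=1$ is clear, so we assume $n\geq2$. We will allow the Higgs field a simple pole at a point $p$. Put $\nu=n(n-1)/2$. Spectral curves of degree $n$ in the total space of $\Omega_C(p)$ have arithmetic genus $\tilde g=\delta'+\nu$.

Call $\xi\in\mathfrak{sl}_n$ \emph{generic} if its eigenvalues are distinct and no proper non-empty subset of them sums to zero. By the residue theorem, a Higgs field with generic residue has a geometrically integral spectral curve. Such a Higgs bundle is therefore stable, whatever its degree.

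\subsection{Generic residues}
Here we work with a pointed curve $(C,p)$ over $\BF_q$, of large characteristic. Let $\xi\in\mathfrak{sl}_n(\BF_q)$ be generic, with centralizer $\ft_\rho=\prod_{i=1}^\ell\BF_{q^{\rho_i}}$ in $\mathfrak{gl}_n(\BF_q)$. Put
\[
S_\xi(t)=\sum_{(E,\theta)}\frac{q^{h^0(E)}-1}{q-1}\,t^{\chi(E)}.
\]
The sum is over isomorphism classes of $\theta:E\to E\otimes\Omega_C(p)$, of all degrees, with residue conjugate to $\xi$. Write $\mathsf p_\rho$ for the power sum symmetric function.

\begin{prop}\label{prop4.2}
We have $S_\xi(t)=(-1)^{n-\ell}q^{\tilde g}\langle A,\mathsf p_\rho\rangle$, where $D=\{p\}$.
\end{prop}

\begin{proof}
Fix a non-trivial additive character $\mathbf e$ of $\BF_q$. By Serre duality, the residues of the Higgs fields on $E$ form the annihilator of the image of $\End E\to\End E_p$. By Riemann--Roch, the number of $\theta$ with residue in the orbit $O_\xi$ is then
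\begin{equation}\label{ntheta}
q^{n^2(g-1)}\sum_{\varphi\in\End E}\ \sum_{x\in O_\xi}\mathbf e(\Tr x\varphi_p).
\end{equation}

Take a set of variables $X_f$ for each closed point $f\in\BA^1$. Given a matrix $\phi$, its $f$-primary part is a vector space over $\BF_{q^{\deg f}}$ with a nilpotent operator. Count the flags in it stable under this operator, recording their types in the variables $X_f$. Let $\mathrm{ch}(\phi)$ be the product of these symmetric functions over all $f$. Its pairings with power sums are Green functions.

For $y=(y_i)\in\ft_\rho$, let $f_i$ be the closed point under $y_i$, and put $\mathsf p_y=\prod_i\mathsf p_{\rho_i/\deg f_i}[X_{f_i}]$. The formula of Springer, Kazhdan, and Letellier for the Fourier transform of a regular semisimple orbit (\cite[Chapter 7]{Le}, \cite[Section 2]{HLRV}) reads
\begin{equation}\label{KL}
\sum_{x\in O_\xi}\mathbf e(\Tr x\phi)=(-1)^{n-\ell}q^\nu\sum_{y\in\ft_\rho}\mathbf e(\Tr\xi y)\,\langle\mathrm{ch}(\phi),\mathsf p_y\rangle.
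\end{equation}

Let $\Psi_\epsilon$ be the sum of $q^{\epsilon h^0(E)}t^{\chi(E)}\mathrm{ch}(\varphi_p)/|\Aut E|$ over all $E\in\CT_b$ and all $\varphi\in\End E$. Primary decomposition gives
\[
\Psi_\epsilon=\prod_f\Phi_\epsilon^{(\deg f)}(X_f;t^{\deg f}).
\]
We claim that
\begin{equation}\label{claim}
\sum_{y\in\ft_\rho}\mathbf e(\Tr\xi y)\,\langle\Psi_\epsilon,\mathsf p_y\rangle=q\,\langle a_\epsilon,\mathsf p_\rho\rangle.
\end{equation}

The adjoint of multiplication by a power sum is a derivation. So the left side of (\ref{claim}) is a sum, over the set partitions of $\{1,\dots,\ell\}$, of products over the blocks $J$ of
\[
\sum_{e\mid\gcd(\rho_i:\,i\in J)}\Sigma_{J,e}\,\Big\langle\log\Phi^{(e)}_\epsilon(X;t^e),\ \prod_{i\in J}\mathsf p_{\rho_i/e}\Big\rangle,
\]
where
\[
\Sigma_{J,e}=\frac1e\sum_{(k_i)\in(\BZ/e)^J}\ \sum_{y:\ \BF_q(y)=\BF_{q^e}}\mathbf e\Big(\sum_{i\in J}\Tr_{\BF_{q^{\rho_i}}/\BF_q}\big(\xi_iy^{q^{k_i}}\big)\Big).
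\]
For $y$ in a subfield $\BF_{q^{e'}}$, the argument of $\mathbf e$ is $\Tr_{\BF_{q^{e'}}/\BF_q}(cy)$, where $c$ is a sum of $\sum_{i\in J}\rho_i/e'$ distinct eigenvalues of $\xi$. By genericity, $c=0$ exactly when $e'=1$ and $J=\{1,\dots,\ell\}$. M\"obius inversion shows that $\Sigma_{J,e}=0$ for a proper subset $J$, and that $\Sigma_{J,e}=\mu(e)\,q\,e^{\ell-1}$ for the full set. By (\ref{KS}), the left side of (\ref{claim}) is
\[
q\sum_{ej\mid\gcd(\rho)}\mu(e)\,(ej)^{\ell-1}\big\langle a_\epsilon^{(ej)}(X;t^{ej}),\mathsf p_{\rho/ej}\big\rangle=q\,\langle a_\epsilon,\mathsf p_\rho\rangle.
\]
This proves the claim.

Each $(E,\theta)$ in $S_\xi$ has $q-1$ automorphisms. The proposition now follows from (\ref{ntheta}), (\ref{KL}), and the difference of (\ref{claim}) for $\epsilon=1$ and $\epsilon=0$, on letting $b\to\infty$.
\end{proof}

\subsection{Varying the residue}\label{Sec4.2}
We return to $\BC$. Let $\CN$ be the nonsingular moduli space of stable $\Omega_C(p)$-twisted Higgs bundles of rank $n$ and degree $d$, with Hitchin map $\mathsf h:\CN\to\CA$. Let $\ft\subset\mathfrak{sl}_n$ be the diagonal subalgebra, and put $\fc=\ft/S_n$. The characteristic polynomial of the residue is a linear surjection $\mathsf r:\CA\to\fc$. Its kernel $\CA_0$ has dimension $\tilde g$. Let $\CA^\circ\subset\CA$ be the locus of generic residues.

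The residue map $\CN\to[\mathfrak{sl}_n/\mathrm{PGL}_n]$ is smooth; compare \cite[Section 4]{MS1}. Indeed, the cokernel of its differential in $\mathfrak{gl}_n$ is dual to the space of Higgs endomorphisms, which are scalars. Let $\widetilde\CN$ parametrize the points of $\CN$ together with a full flag in $E_p$ preserved by the residue. Then $\widetilde\CN\to\ft$ is smooth, and it factors through a proper map
\[
\tilde{\mathsf h}:\widetilde\CN\to\CA\times_\fc\ft\simeq\CA_0\times\ft.
\]
Write
\[
R\mathsf h_*\BQ\simeq\bigoplus_i\CP^i[-i],\qquad R\tilde{\mathsf h}_*\BQ\simeq\bigoplus_i\widetilde\CQ^i[-i],
\]
with $\CP^i[\dim\CA]$ and $\widetilde\CQ^i[\dim\CA]$ perverse. Let $\CQ^i$ be the direct image of $\widetilde\CQ^i$ under the finite map to $\CA$. Springer theory \cite{BM} gives an action of $S_n$ on $\CQ^i$. Over $\CA^\circ$ it is the action by deck transformations of $\ft\to\fc$, and $\widetilde\CQ^i$ is the pullback of $\CP^i$. Put
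\[
V^{i,j}=H^j_c(\CA_0,\CQ^i[-i]).
\]

\begin{lem}\label{lem4.3}
\begin{enumerate}
\item[(a)] The sign part of $V^{i,j}$ is $\Gr^P_{i-\nu}H_c^{j-2\nu}(\CM_n(C))(-\nu)$.
\item[(b)] The sheaf $R^j\mathsf r_!(\CQ^i[-i])$ is the direct image of a constant sheaf on $\ft$.
\item[(c)] Over $\CA^\circ$, the relative Hilbert schemes of points of the spectral curves are nonsingular. The perverse cohomology sheaves of their direct images, and those of $R\mathsf h_*\BQ$, are intermediate extensions from the locus of nonsingular spectral curves.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $\widetilde\CN\to\ft$ is smooth and $\tilde{\mathsf h}$ is proper, each $\widetilde\CQ^i$ has no vanishing cycles along a linear function on $\ft$. Restricting to hyperplanes one at a time shows that $\CQ^i|_{\CA_0}[\tilde g]$ is perverse.

On the nilpotent cone, the sign part of the Springer sheaf is $\BQ_0[-2\nu](-\nu)$, supported at the origin \cite{BM}. The locus of zero residue in $\CN$ is $\CM_n(C)$, and its Hitchin base is a closed subspace of $\CA_0$ of dimension $\tilde g-\nu$. Proper base change and comparison of perverse degrees give (a).

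(b) It suffices to show that the direct images with compact supports of $\BQ$ under $\widetilde\CN\to\ft$ are local systems, since their summands are then constant. Choose the splitting $\CA\simeq\CA_0\times\fc$ to be $\BG_m$-equivariant. Pull $\widetilde\CN$ back along the map $\ft\times\BA^1\to\ft$, $(\xi,s)\mapsto s\xi$. Remove the part over the origin of $\CA_0\times\BA^1$, and divide by the $\BG_m$ scaling $\theta$ and $s$. The result is a Deligne--Mumford stack, smooth and proper over $\ft$. The divisor $s=0$ is smooth over $\ft$, and its complement is $\widetilde\CN$. This proves (b).

(c) Over $\CA^\circ$ the spectral curves are integral and locally planar, and the general one is nonsingular. Their relative compactified Jacobian is open in $\CN$, hence nonsingular. For such a family, (c) is the support theorem of Migliorini--Shende \cite{MiS} and Maulik--Yun \cite{MY}.
\end{proof}

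\subsection{Proof of Theorem \ref{thm4.1}}
Spread $(C,\sigma)$ out over a finitely generated ring, and perform the constructions of Section \ref{Sec4.2} with $p$ varying in $C$. We now use $\ell$-adic coefficients. By generic base change \cite[Section 6.1]{BBD}, the geometric statements of Section \ref{Sec4.2} hold at every geometric point of a dense open subset $U$ of the model of $C$. We may also assume that specialization preserves $H^1(C)$ and $\Gr^PH^*_c(\CM_n(C))$, with their $\sigma$-actions.

Choose a closed fiber over a field $\BF_{q_0}$ of large characteristic which meets $U$. Let $\Fr_0$ be its Frobenius. For $q=q_0^s$, take the form of this fiber over $\BF_q$ whose Frobenius is $\Fr=\sigma\Fr_0^s$. For all large $s$, this form has a rational point $p$ in $U$, and generic elements $\xi\in\mathfrak{sl}_n(\BF_q)$ of every type $\rho$ exist. Let $c\in\fc(\BF_q)$ be the image of $\xi$.

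A Higgs bundle over $a\in\CA^\circ$ is a rank one torsion free sheaf on the Gorenstein curve $C_a$. Such a sheaf with a non-zero section, up to scalars, is the same as a subscheme of $C_a$ of length $\chi+\tilde g-1$. By Lemma \ref{lem4.3}(c), Macdonald's formula for the symmetric powers of a nonsingular curve extends over $\CA^\circ$, compatibly with Frobenius. Therefore
\begin{align*}
t^{\tilde g-1}S_\xi(t)&=\sum_{a\in\mathsf r^{-1}(c)(\BF_q)}\ \sum_{i\geq0}\big|C_a^{[i]}(\BF_q)\big|\,t^i\\
&=\frac{\sum_{i,j}(-1)^jt^i\Tr\big(\Fr\mid H^j_c(\mathsf r^{-1}(c),\CP^i[-i])\big)}{(1-t)(1-qt)}.
\end{align*}

By Lemma \ref{lem4.3}(b), the global sections of $R^j\mathsf r_!(\CQ^i[-i])$ map isomorphically to its stalk $V^{i,j}$ at $0$. Its stalk at $c$ is a sum of copies of $H^j_c(\mathsf r^{-1}(c),\CP^i[-i])$, indexed by the points of $\ft$ over $c$. The global sections map isomorphically to each copy. Both restriction maps commute with $S_n$ and $\Fr$. A given point over $c$ is fixed by $\tau\Fr$ for some $\tau\in S_n$ of cycle type $\rho$. So the trace in the last display equals $\Tr(\tau\Fr\mid V^{i,j})$. By Proposition \ref{prop4.2},
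\[
\sum_{i,j}(-1)^jt^i\Tr(\tau\Fr\mid V^{i,j})=\mathrm{sgn}(\tau)\,(qt)^{\tilde g}\,\frac{(1-t)(1-qt)}{t}\,\langle A,\mathsf p_\rho\rangle.
\]
Multiply by $\mathrm{sgn}(\tau)$ and average over $S_n$. The average of $\mathsf p_\rho$ is $h_n$. Lemma \ref{lem4.3}(a) and (\ref{Ah}) give, under the substitution (\ref{subst}),
\begin{equation}\label{frob}
\sum_{k,j}(-1)^jt^k\Tr\big(\sigma\Fr_0^s\mid\Gr^P_kH^j_c(\CM_n(C))\big)=(qt)^{\delta'}\,\BH_n\big(z,w;\alpha/\sqrt q\big).
\end{equation}

It remains to remove Frobenius. On the right side of (\ref{frob}), the coefficient of $t^k$ is a fixed polynomial in $q=q_0^s$ and the $\alpha_i$. Since $\sigma$ commutes with $\Fr_0$, we have $\alpha_i=u_i\beta_i^s$, where the $u_i$ are the eigenvalues of $\sigma$ and $|\beta_i|=q_0^{1/2}$. On the left side, $H^j_c$ is pure of weight $j$, because $\CM_n(C)$ is nonsingular and $\BG_m$ contracts it to a proper fiber.

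So both coefficients are finite linear combinations of functions $s\mapsto\vartheta^s$, and these functions are linearly independent on large $s$. We may therefore replace each $\vartheta^s$ with $|\vartheta|=q_0^{j/2}$ by the indeterminate power $(zw)^j$. This sends $q$ to $(zw)^2$ and $\alpha_i$ to $u_izw$. With $t=w^{-2}$, we obtain
\[
\sum_{k,j}(-1)^j\Tr\big(\sigma\mid\Gr^P_kH^j_c\big)\,w^{-2k}(zw)^j=z^{2\delta'}\,\BH_n(z,w;\mathbf u).
\]
Finally, $\Gr^P_kH^j$ is dual to $\Gr^P_{2\delta'-k}H_c^{4\delta'-j}$, and $\sigma$ has the same trace on a rational representation and on its dual. The theorem follows. \qed

\section{The variant cohomology}\label{Sec5}

In this section cohomology has complex coefficients. Let $\kappa$ have order $m$, and let $\gamma\in\Gamma$ correspond to it under the Weil pairing. Let $f:C'\to C$ be the associated cyclic \'etale cover of degree $m$, with Galois group $\Delta$. Put
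\[
r=n/m,\qquad g'=m(g-1)+1,\qquad d_\gamma=n(n-r)(g-1).
\]

\subsection{Endoscopy}
Let $\CM(f)\subset\CM_r(C')$ be the locus where $\det f_*E\simeq L$ and $\Tr f_*\theta=0$. The groups $\Gamma$ and $\Delta$ act on it, and the actions commute. We use the following results of Maulik--Shen \cite[Section 1 and Theorem 3.2]{MS1}.

The quotient $\CM(f)/\Delta$ is the fixed locus $\CM_\gamma\subset\MD$ of $\gamma$. The image of $\CM_\gamma$ in $\Lambda$ has codimension $d_\gamma$, and it is the quotient by $\Delta$ of the Hitchin base of $\CM(f)$. There is an isomorphism
\[
(R\pi_*\BC)_\kappa\simeq(R\pi_*\BC_{\CM_\gamma})_\kappa[-2d_\gamma].
\]
Consequently,
\begin{equation}\label{endo}
\Gr^P_kH^j(\MD)_\kappa\simeq\big(\Gr^P_{k-d_\gamma}H^{j-2d_\gamma}(\CM(f))_\kappa\big)^\Delta.
\end{equation}
Moreover, through the determinant, the components of $\CM(f)$ form a torsor under $\pi_0(\mathrm{Prym}(C'/C))\simeq\BZ/m$. The group $\Gamma$ acts on them through a surjection onto this group, and $\kappa$ comes from a faithful character of it.

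\subsection{Proof of Theorem \ref{thmC}}
We first find the action of $\Delta$ on the components, as in \cite[Section 7]{HT}. We have
\[
\pi_0(\mathrm{Prym}(C'/C))=\mathrm{coker}\big(H_1(C',\BZ)\to H_1(C,\BZ)\big)=\Delta,
\]
and the divisor $\sigma(x)-x$ has class $\sigma$. So $\sigma\in\Delta$ translates the components by $\sigma^{\pm d}$. Since $d$ is prime to $m$, this action is simply transitive.

It follows that $H^0(\CM(f))_\kappa$ is spanned by a nowhere vanishing function, on which $\Delta$ acts by a faithful character $\chi^{-1}$. Multiplication by this function preserves the perverse filtration. It identifies the $\chi$-isotypic part of $H^*(\CM(f))^\Gamma$ with $(H^*(\CM(f))_\kappa)^\Delta$.

Tensor product with rank one Higgs bundles pulled back from $C$ gives
\[
\big(\CM(f)\times T^*\Pic^0(C)\big)/\Gamma\simeq\CM_r(C').
\]
This isomorphism is $\Delta$-equivariant, and it lies over an isomorphism of Hitchin bases. Hence
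\begin{equation}\label{kunneth}
H^*(\CM_r(C'))\simeq H^*(\CM(f))^\Gamma\otimes H^*(\Pic^0(C)),
\end{equation}
compatibly with $\Delta$ and with the perverse filtrations. In the variables of Theorem \ref{thm4.1}, the last factor contributes $(z-w)^{2g}$. The shift in (\ref{endo}) changes no monomial, because $\frac12\dim\CM(f)=\delta-d_\gamma$. So the left side of (\ref{formula}) equals
\[
\frac{1}{m\,(z-w)^{2g}}\sum_{\sigma\in\Delta}\chi(\sigma)^{-1}\,\BH_r(z,w;\mathbf u_\sigma),
\]
where $\mathbf u_\sigma$ lists the eigenvalues of $\sigma$ on $H^1(C')$.

By the Lefschetz formula, $H^1(C')$ is the sum of two trivial representations and $2g-2$ regular representations of $\Delta$. Thus $\mathbf u_\sigma=\mathbf u_{m,e}$ when $\sigma$ has order $e$. The sum of $\chi(\sigma)^{-1}$ over the elements of order $e$ is $\mu(e)$. This gives (\ref{formula}). \qed

\subsection{Proof of Theorem \ref{thm0.3}}
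By Theorems \ref{thmSu} and \ref{thmC}, only the bounds remain. On $\CM(f)$ the perversity of a class is at most its degree, so (\ref{endo}) gives $j-k\geq d_\gamma$. For $m=1$, equality holds on $H^0$. For $m>1$, it holds on the $\chi$-part of $H^1(\Pic^d(C'))\subset H^1(\CM_r(C'))$. This part is non-zero, has perversity $1$, and lies in the first factor of (\ref{kunneth}).

The monomial $z^{2\delta-j}w^{2k-j}$ has total degree $2\delta-2(j-k)$. For the upper bound and its sharpness, we must show that (\ref{formula}) vanishes at the origin to order exactly
\[
2\delta-2c_n=(2g'-2)r+2-2g.
\]
In genus $g'$, the factor of a box in (\ref{hook}) has order $(2g'-2)(2\min(a,l)+1)$, plus $2$ if $a=l$. A non-empty partition has a box with $a=l=0$. So the term of $\lambda$ has order at least $(2g'-2)|\lambda|+2$, with equality only if $\lambda$ is a row or a column.

When we solve (\ref{hook}) for $\BH_r$, products of several terms have larger order, and so do terms evaluated at $(z^j,w^j)$ with $j>1$. Hence the lowest homogeneous part of $\BH_r$ comes from $(r)$ and $(1^r)$. It equals
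\[
\prod_{i=1}^{2g'}(z-u_iw)\cdot\frac{z^{2b}-w^{2b}}{z^2-w^2},\qquad b=(g'-1)(r-1)+1,
\]
and has degree $(2g'-2)r+2$. Averaging the first factor against $\chi^{-1}$ gives the signed graded dimension of the $\chi$-part of $\bigwedge^*H^1(C')$, which is non-zero. Division by $(z-w)^{2g}$ gives the required order. \qed

\end{document}
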